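\documentclass[11pt]{article}
\usepackage{fullpage,microtype,amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\TV}{d_{\mathrm{TV}}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cl}[theo]{Claim}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title{The Gap between Distribution Testing and\\ Quantum Spectrum Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

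\begin{abstract}
The eigenvalues of a quantum state form a probability distribution, so every label-invariant property of distributions is also a property of states. Testing it from copies of a state is harder than testing it from samples, because the eigenbasis is unknown. For uniformity the cost is known to be squared, from $\Theta(\sqrt d)$ samples to $\Theta(d)$ copies in dimension $d$.

We prove that the cost is never more than squared. If a label-invariant property can be tested with $\Lambda$ samples, tolerantly or not, then the same property of the spectrum can be tested with $\Oh(\Lambda\cdot\min\{\Lambda,d\})$ copies. No logarithmic factor is lost.

This follows from a theorem on partial learning. Let $K$ be the expected number of distinct symbols among $n$ samples from the spectrum. From $\Oh(nK)$ copies one can compute a distribution that, up to relabeling, $n$ samples cannot tell from the spectrum. Hence every classical algorithm for a label-invariant task, including estimation and learning, can be run on a quantum state as a black box. We also show that the bound $\Oh(nK)$ is optimal for all $1\le K\le n$.
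\end{abstract}

\section{Introduction}

Let $\rho$ be a quantum state of dimension $d$, and let $\alpha$ be the list of its eigenvalues. This list is a probability distribution on $[d]=\{1,\dots,d\}$, defined up to the order of its entries. Fix a property $\cP$ of distributions that is \emph{label-invariant}, meaning that it does not depend on this order. We wish to decide whether $\alpha$ is $\eta$-close to $\cP$ or $\eps$-far from it, where $0\le\eta<\eps\le2$. In \emph{distribution testing} the algorithm receives independent samples from $\alpha$, and the number it needs is the \emph{sample complexity}. In \emph{spectrum testing} it receives copies of $\rho$, which it may measure jointly, and the number it needs is the \emph{copy complexity}. Spectrum testing covers all unitarily invariant properties of states, such as being maximally mixed, having low rank, or having high entropy~\cite{MW16,OW15}.

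An algorithm that knew the eigenbasis of $\rho$ could turn each copy into a sample. Not knowing it has a price, and in the basic examples the price is a square. For constant accuracy, testing uniformity takes $\Theta(\sqrt d)$ samples~\cite{Pan08} and $\Theta(d)$ copies~\cite{CHW07,OW15}. Estimating the R\'enyi entropy of integer order $s\ge2$ takes $\Theta(d^{1-1/s})$ samples~\cite{AOST17} and $\Theta(d^{2-2/s})$ copies~\cite{AISW20}. The empirical distribution learns $\alpha$ from $\Oh(d)$ samples, and its quantum counterpart uses $\Oh(d^2)$ copies~\cite{KW01,OW16}. Each of these quantum bounds has its own proof, and none of the proofs treats the classical algorithm as a black box. They leave the following question.
\begin{center}
\emph{Is the copy complexity of every spectrum property at most quadratic\\ in its sample complexity?}
\end{center}
This paper answers the question affirmatively.

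\subsection{Our results}

We state the results informally here, and give the definitions in Section~\ref{sec:pre}.

\begin{theo}[Informal]\label{thm:test-inf}
If a label-invariant property of distributions on $[d]$ can be tested with $\Lambda$ samples, then the corresponding spectrum property can be tested with $\Oh(\Lambda\cdot\min\{\Lambda,d\})$ copies, for the same proximity parameters.
\end{theo}

The hidden constant is absolute, and the theorem covers both tolerant and non-tolerant testers. Uniformity testing shows that the exponent $2$ cannot be lowered.

We obtain Theorem~\ref{thm:test-inf} from a statement that does not mention any property. Call the list of multiplicities in a sample, with the labels erased, its \emph{fingerprint}. Write $K$ for the expected number of distinct symbols among $n$ samples from $\alpha$, so that $K$ is at most $n$ and at most the rank of $\rho$.

\begin{theo}[Informal]\label{thm:learn-inf}
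From $\Oh(nK/\delta^2)$ copies of $\rho$ one can compute a distribution $\beta$ such that the fingerprints of $n$ samples from $\beta$ and of $n$ samples from $\alpha$ are within expected total variation distance $\delta$.
\end{theo}

The distribution $\beta$ need not be close to $\alpha$. Indeed, the number of copies does not grow with $d$. It is nevertheless a valid substitute for $\alpha$ in any label-invariant task that uses $n$ samples. For example, for constant accuracy, known classical algorithms immediately give $\Oh(d^2/\log^2d)$ copies for estimating the von Neumann entropy or the whole spectrum, and $\Oh(r^2/\log^2r)$ copies for testing whether the rank is at most $r$ (Corollary~\ref{cor:app}).

Theorem~\ref{thm:learn-inf} says that one sample costs $\Oh(K)$ copies. This rate is the best possible throughout its range, even for decision problems.

\begin{theo}[Informal]\label{thm:lb-inf}
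For all $1\le\kappa\le n$ there is a label-invariant decision problem that can be solved with $\Oh(n)$ samples, in which $\Oh(\kappa)$ distinct symbols are seen in expectation, and whose quantum version requires $n\kappa$ copies.
\end{theo}

Our bounds concern the number of copies only. We do not optimize the constant, which is very large, and we make no claim about running time.

\subsection{Related works}

Our approach comes from Chakraborty, Fischer, Ghosh, Mishra and Sen~\cite{CFGMS22}, who proved a nearly quadratic bound on the gap between tolerant and non-tolerant testing of label-invariant properties. They use a $\Lambda$-sample tester only as a black box. They split the domain into heavy and light elements, and use label-invariance to exchange the light elements for others. They then learn just the part of the input that the tester can see, and search for a distribution that agrees with it. We follow this plan of \emph{partial learning}. The blindness of symmetric testers to light elements goes back to Valiant~\cite{Val11}, and the use of fingerprints to Batu, Fortnow, Rubinfeld, Smith and White~\cite{BFRSW00}.

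The summary learned in~\cite{CFGMS22} consists of the masses above roughly $1/\Lambda^2$. There can be $\Lambda^2$ of them, and the bound of O'Donnell and Wright~\cite{OW16} for learning that many eigenvalues is of order $\Lambda^4$. Another generic route is to learn all of $\alpha$ to squared Hellinger distance $\Oh(1/\Lambda)$, which takes $\Oh(\Lambda d^2)$ copies~\cite{OW17}. We know of no earlier general bound that is quadratic in $\Lambda$. To reach it we learn a different summary, the law of the fingerprint.

The measurement we use is weak Schur sampling, which Keyl and Werner~\cite{KW01} applied to spectrum estimation. Childs, Harrow and Wocjan~\cite{CHW07} proved the quantum form of the birthday paradox, on which our lower bound is built. O'Donnell and Wright~\cite{OW15} developed spectrum testing systematically; see also Wright's thesis~\cite{Wri16}. Normalized characters of the symmetric group are well-known unbiased estimators of power sums of the spectrum, and their variances are analyzed in~\cite{OW15,BOW19,AISW20}. The orthogonal decomposition that we use for the variance is due to Hoeffding~\cite{Hoe48}, and in the quantum setting to Gu\c t\u a and Butucea~\cite{GB10}. Our main new step is Lemma~\ref{lem:coef}, which controls the entire fingerprint law at once.

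Entropy and spectrum estimation are under active study with methods tailored to them; see, for instance,~\cite{AISW20,PTTW25}. We claim neither priority nor optimality for the individual rates in Corollary~\ref{cor:app}. They are included to illustrate the general theorem.

\paragraph*{Organization of the paper}
Section~\ref{sec:pre} collects definitions and standard facts, and Section~\ref{sec:over} outlines the arguments. We prove Theorem~\ref{thm:learn-inf} in Section~\ref{sec:learn}, deduce Theorem~\ref{thm:test-inf} in Section~\ref{sec:test}, and prove Theorem~\ref{thm:lb-inf} in Section~\ref{sec:lb}.

\section{Notation and definitions}\label{sec:pre}

We write $\Delta_d$ for the set of distributions on $[d]$, and $\Par(n)$ for the set of partitions of the integer $n$. A \emph{state} is a positive semidefinite $d\times d$ matrix of trace $1$, and its \emph{spectrum} is the list of its eigenvalues in any order. The Frobenius norm is $\|\cdot\|_F$, and $\TV$ is half of the $\ell_1$ distance. We put $(m)_j=m(m-1)\cdots(m-j+1)$.

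\begin{defi}[Spectrum property]
Let $\cP\subseteq\Delta_d$ be nonempty, closed, and invariant under permutations of $[d]$. The corresponding \emph{spectrum property} is the set of states whose spectrum lies in $\cP$.
\end{defi}

Distances are measured in $\ell_1$ norm for distributions and in trace norm for states. The $\ell_1$ distance between two sorted spectra is at most the trace norm distance between the states~\cite{Bha97}, with equality for states that are diagonal in the same sorted order. So the distance of a state from the spectrum property equals the distance of its spectrum from $\cP$.

\begin{defi}[$(\eta,\eps)$-tester]
In either model, an \emph{$(\eta,\eps)$-tester} accepts inputs at distance at most $\eta$ from the property, and rejects inputs at distance at least $\eps$, each with probability at least $2/3$.
\end{defi}

\begin{defi}[Fingerprint law]
The \emph{fingerprint} of a word $\omega\in\Omega^n$ is the partition of $n$ formed by the multiplicities of its symbols. For a finite set $\Omega$ and $z\in\C^\Omega$, define $P_n(z)\in\C^{\Par(n)}$ by
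\[
P_n(z)(\mu)=\sum_{\omega\text{ with fingerprint }\mu}z_{\omega_1}\cdots z_{\omega_n}.
\]
If $z$ is a distribution, then $P_n(z)$ is the law of the fingerprint of $n$ samples from $z$.
\end{defi}

The vector $P_n(z)$ does not change when we permute the entries of $z$ or insert zeros. Its coordinates are multiples of the monomial symmetric functions. Since power sums generate the symmetric functions over the rationals~\cite{Mac95}, there are rational numbers $M_{\mu\tau}$, independent of $\Omega$, with
\[
P_n(z)(\mu)=\sum_{\tau\in\Par(n)}M_{\mu\tau}\prod_i\Big(\sum_{s\in\Omega}z_s^{\tau_i}\Big).
\]
For any complex square matrix $X$ we set $P_n(X)(\mu)=\sum_\tau M_{\mu\tau}\prod_i\tr(X^{\tau_i})$. This is a polynomial in the entries of $X$, and $P_n(X)=P_n(z)$ when $z$ lists the eigenvalues of $X$ with algebraic multiplicity.

\begin{defi}[Visible support size]
For $\alpha\in\Delta_d$, let $K_n(\alpha)=\sum_a\min\{1,n\alpha_a\}$.
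\end{defi}

We have $1\le K_n(\alpha)\le\min\{n,d\}$. The expected number of distinct symbols in $n$ samples is $\sum_a(1-(1-\alpha_a)^n)$, which lies between $(1-1/e)K_n(\alpha)$ and $K_n(\alpha)$.

\subsection{Useful facts}

The symmetric group $S_m$ acts on $(\C^d)^{\otimes m}$ by permuting the factors. We use the same letter for a permutation and its operator, and write $\chi^\lambda$ for the irreducible character indexed by $\lambda\in\Par(m)$. \emph{Weak Schur sampling} is the projective measurement onto the isotypic components of this action.

\begin{fact}[Schur--Weyl duality; see~\cite{CHW07,Wri16}]\label{fact:sw}
\leavevmode
\begin{enumerate}
\item[(i)] If $\pi\in S_m$ has cycle type $\tau$, then $\tr(\pi X^{\otimes m})=\prod_i\tr(X^{\tau_i})$.
\item[(ii)] The average of all permutations of cycle type $\tau$ acts on the component $\lambda$ as the real scalar $\chi^\lambda(\tau)/\chi^\lambda(1^m)$.
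\item[(iii)] On $\rho^{\otimes m}$, the outcome $\lambda$ has probability $\frac{\chi^\lambda(1^m)}{m!}\sum_\pi\chi^\lambda(\pi)\tr(\pi\rho^{\otimes m})$.
\item[(iv)] The average of $(V\rho V^\dagger)^{\otimes m}$ over Haar random unitaries $V$ is a mixture of the maximally mixed states on the components, with the weights in (iii).
\end{enumerate}
\end{fact}

\begin{lem}[Kahan~\cite{Kah75}]\label{lem:kahan}
Let $H$ be Hermitian, and let $H'$ be any complex matrix of the same size. Their eigenvalues $x_i$ and $z_i$ can be ordered so that $\sum_i|x_i-z_i|^2\le2\|H'-H\|_F^2$.
\end{lem}

\begin{proof}
Work in an orthonormal basis in which $H'$ is upper triangular, with diagonal $(z_i)$. The Hoffman--Wielandt inequality~\cite{Bha97} for $H$ and $\diag(\operatorname{Re}z_i)$ gives an ordering with
\[
\sum_i(x_i-\operatorname{Re}z_i)^2\le\sum_i(H_{ii}-\operatorname{Re}z_i)^2+2\sum_{i>l}|H_{il}|^2 .
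\]
Add $\sum_i(\operatorname{Im}z_i)^2$ to both sides. The matrix $H'-H$ has diagonal entries $z_i-H_{ii}$ and entries $-H_{il}$ below the diagonal, so the right side becomes at most $2\|H'-H\|_F^2$.
\end{proof}

\section{Overview of our results}\label{sec:over}

\subsection{Overview of Theorem~\ref{thm:test-inf} and Theorem~\ref{thm:learn-inf}}

A tester for a label-invariant property gains nothing from the labels. Its behavior on $\alpha$ is therefore determined by $P_n(\alpha)$, and it suffices to learn this vector in $\ell_1$ norm. Each coordinate of $P_n(\alpha)$ is a polynomial in $\rho$, and has a natural unbiased estimator. These estimators commute, so one measurement evaluates all of them. Their coefficients can be huge and have mixed signs, and our task is to show that they concentrate anyway.

We first bound the variances by the Taylor coefficients of $P_n(\rho+Z)$, viewed as a function of the entries of a complex matrix $Z$ (Lemma~\ref{lem:var}). The terms of degree $j$ are discounted by about $m^{-j}$ when $m$ copies are used. Unitary invariance eliminates most monomials, and the total weight of the remaining ones has no dependence on $d$ (Claim~\ref{cl:count}).

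A monomial of degree $j$ involves at most $j$ rows and columns. By Cauchy's formula, we can bound its coefficient by perturbing just this block of $\rho$. The perturbation moves at most $j$ eigenvalues into the complex plane, and we compare the resulting complex fingerprint law with a fixed probability distribution.

Here we split the eigenvalues into heavy and light ones, at the threshold $1/n$. A heavy eigenvalue that moves only a little is compared with its old value. A light eigenvalue may change by an enormous factor, so that comparison would be useless. But fingerprints ignore labels, and we may transfer such an eigenvalue to a fresh dummy element of suitable mass. The same dummies serve all choices of the block, and this is what gives an $\ell_1$ bound with no dependence on $d$ (Lemma~\ref{lem:coef}). In the end, the terms of degree $j$ contribute $\Oh(nK/m)^{j/2}$ to the error, and these contributions form a geometric series.

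\subsection{Overview of Theorem~\ref{thm:lb-inf}}

We put a mass of about $\kappa/n$ uniformly on either $\kappa^2$ or $2\kappa^2$ elements, and the remaining mass on one element. Classically, $\Oh(\kappa)$ samples from the light part reveal its size through collisions. A quantum algorithm needs $\Omega(\kappa^2)$ copies of the light part, and only a fraction of about $\kappa/n$ of its copies land there.

\section{Partial learning of the spectrum (Proof of Theorem~\ref{thm:learn-inf})}\label{sec:learn}

\begin{theo}[Theorem~\ref{thm:learn-inf} formalized]\label{thm:learn}
There is an absolute constant $C_0$ with the following property. For all $d$ and $m\ge n\ge1$, there is an algorithm that measures $m$ copies of a $d$-dimensional state and outputs $\widehat P\in\R^{\Par(n)}$ and $\beta\in\Delta_d$. If the state has spectrum $\alpha$, and $m\ge C_0\,nK_n(\alpha)/\delta^2$ for some $0<\delta\le1$, then
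\[
\E\,\|\widehat P-P_n(\alpha)\|_1\le\delta
\qquad\text{and}\qquad
\E\,\TV\big(P_n(\beta),P_n(\alpha)\big)\le\delta .
\]
\end{theo}

The algorithm will use only weak Schur sampling, whose outcome distribution depends only on the spectrum. So in the analysis we assume that $\rho=\diag(\alpha)$.

Let $k=(k_{ab})$ range over the $d\times d$ matrices of nonnegative integers. For a matrix $Z$ and a vector $\gamma\in\R^d$, write
\[
|k|=\sum_{a,b}k_{ab},\qquad k!=\prod_{a,b}k_{ab}!,\qquad Z^k=\prod_{a,b}Z_{ab}^{k_{ab}},\qquad \gamma^{[k]}=\prod_{a,b}\gamma_a^{k_{ab}}.
\]
Call $k$ \emph{balanced} if $\sum_bk_{ab}=\sum_bk_{ba}$ for every $a$. For a distribution $R$ on $\Par(n)$ and $v\in\C^{\Par(n)}$, let
\[
\|v\|_R^2=\sum_\mu\frac{|v(\mu)|^2}{R(\mu)},
\]
with the conventions $0/0=0$ and $c/0=\infty$ for $c>0$. Finally, define the vector-valued entire function $G$ and its Taylor coefficients $c_k\in\C^{\Par(n)}$ by
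\begin{equation}\label{eq:G}
G(X)=e^{n(1-\tr X)}P_n(X),\qquad G(\rho+Z)=\sum_kc_kZ^k .
\end{equation}

The proof rests on the next two lemmas, which are proved in Section~\ref{sec:lemmas}. If $A$ is an operator on $(\C^d)^{\otimes n}$ that commutes with $S_n$, and $S$ is a set of $n$ tensor factors, then $A_S$ denotes $A$ acting on those factors.

\begin{lem}\label{lem:var}
Let $A$ be a Hermitian operator on $(\C^d)^{\otimes n}$ that commutes with $S_n$, and let $\widehat A$ be the average of $A_S$ over the $n$-subsets $S\subseteq[m]$. Let $g$ be an entire function of a $d\times d$ matrix such that $g(X)=\tr(AX^{\otimes n})$ whenever $\tr X=1$, and write $g(\rho+Z)=\sum_kg_kZ^k$. Then measuring $\widehat A$ on $\rho^{\otimes m}$ gives a random variable with mean $g(\rho)$ and variance at most
\[
\sum_{j=1}^n\frac1{(m)_j}\sum_{|k|=j}k!\,|g_k|^2\,\alpha^{[k]} .
\]
\end{lem}

\begin{lem}\label{lem:coef}
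Let $u_a=\max\{1,n\alpha_a\}$ and $C=e^{125}$. If $k$ is not balanced, then $c_k=0$. Moreover, for each $j\ge1$ there is a distribution $R_j$ on $\Par(n)$ such that every balanced $k$ with $|k|=j$ satisfies
\[
\|c_k\|_{R_j}^2\le\frac{(Cn^2)^j}{k!\;u^{[k]}} .
\]
\end{lem}

\subsection{Proof of Theorem~\ref{thm:learn}}

The algorithm is as follows.
\begin{enumerate}
\item Perform weak Schur sampling on the $m$ copies, and let $\lambda$ be the outcome.
\item For each $\mu\in\Par(n)$, compute
\[
\widehat P(\mu)=\sum_{\tau\in\Par(n)}M_{\mu\tau}\,\frac{\chi^\lambda(\tau\cup1^{m-n})}{\chi^\lambda(1^m)},
\]
where $\tau\cup1^{m-n}$ is $\tau$ with $m-n$ additional parts equal to $1$.
\item Output $\widehat P$, together with a distribution $\beta\in\Delta_d$ that minimizes $\|P_n(\beta)-\widehat P\|_1$.
\end{enumerate}
The minimum exists because $\Delta_d$ is compact.

\paragraph*{Correctness of the algorithm.}
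We need one counting estimate.

\begin{cl}\label{cl:count}
For every nonnegative $\gamma\in\R^d$, the sum of $\gamma^{[k]}$ over the balanced $k$ with $|k|=j$ is at most $(\sum_a\gamma_a)^j$.
\end{cl}

\begin{proof}
List the pairs $(a,b)$ in lexicographic order, repeating each one $k_{ab}$ times. Let $\omega\in[d]^j$ be the word formed by the second coordinates. Since $k$ is balanced, the word formed by the first coordinates is $\omega$ in sorted order. Hence $\omega$ determines $k$, and $\gamma^{[k]}=\gamma_{\omega_1}\cdots\gamma_{\omega_j}$. Summing over all words gives the bound.
\end{proof}

Let $T_\tau$ be the average of the permutations in $S_n$ of cycle type $\tau$, and put $A_\mu=\sum_\tau M_{\mu\tau}T_\tau$. This operator is Hermitian and commutes with $S_n$. By Fact~\ref{fact:sw}(i), $\tr(A_\mu X^{\otimes n})=P_n(X)(\mu)$.

Averaging $(T_\tau)_S$ over the $n$-subsets $S\subseteq[m]$ gives the average of the permutations in $S_m$ of cycle type $\tau\cup1^{m-n}$. So, by Fact~\ref{fact:sw}(ii), $\widehat P(\mu)$ is the result of measuring $\widehat{A_\mu}$. Apply Lemma~\ref{lem:var} with $g(X)=G(X)(\mu)$. It shows that $\widehat P(\mu)$ has mean $P_n(\alpha)(\mu)$ and variance at most $\sum_{j=1}^nV_j(\mu)$, where
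\[
V_j(\mu)=\frac1{(m)_j}\sum_{|k|=j}k!\,|c_k(\mu)|^2\,\alpha^{[k]} .
\]

Let $K=K_n(\alpha)$ and $\gamma_a=n\alpha_a/u_a=\min\{1,n\alpha_a\}$, so that $\sum_a\gamma_a=K$. Lemma~\ref{lem:coef} and Claim~\ref{cl:count} give
\[
\sum_\mu\frac{V_j(\mu)}{R_j(\mu)}
=\frac1{(m)_j}\sum_{|k|=j}k!\,\|c_k\|_{R_j}^2\,\alpha^{[k]}
\le\frac{(Cn)^j}{(m)_j}\sum_{\substack{|k|=j\\k\text{ balanced}}}\gamma^{[k]}
\le\frac{(CnK)^j}{(m)_j}.
\]

Take $C_0=8C$. Then $m\ge2n$, so $(m)_j\ge(m/2)^j$ for $j\le n$. The last expression is therefore at most $(2CnK/m)^j\le(\delta/2)^{2j}$. As $R_j$ is a probability distribution, the Cauchy--Schwarz inequality gives $\sum_\mu\sqrt{V_j(\mu)}\le(\delta/2)^j$. Hence
\[
\E\,\|\widehat P-P_n(\alpha)\|_1
\le\sum_\mu\Big(\sum_{j=1}^nV_j(\mu)\Big)^{1/2}
\le\sum_{j=1}^n\sum_\mu\sqrt{V_j(\mu)}
\le\sum_{j\ge1}(\delta/2)^j\le\delta .
\]

Finally, $\alpha$ is a candidate in Step 3. So the triangle inequality gives $\|P_n(\beta)-P_n(\alpha)\|_1\le2\|\widehat P-P_n(\alpha)\|_1$, which proves the second bound. \qed

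\subsection{Proof of Lemma~\ref{lem:var} and Lemma~\ref{lem:coef}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
On operators acting on $j$ tensor factors, use the positive semidefinite form $\langle B,B'\rangle=\tr(\rho^{\otimes j}B^\dagger B')$, and write $\|B\|_\rho^2=\langle B,B\rangle$. On one factor define
\[
\cE(B)=\tr(\rho B)I,\qquad \cC(B)=B-\cE(B).
\]
These are complementary idempotents with orthogonal ranges. It follows that the terms in the expansion of $(\cE+\cC)^{\otimes j}(B)$ are pairwise orthogonal. In particular, $\|\cC^{\otimes j}(B)\|_\rho\le\|B\|_\rho$.

Expanding $(\cE+\cC)^{\otimes n}(A)$ and using the symmetry of $A$, we get
\[
A=\sum_{S\subseteq[n]}A^{(|S|)}_S ,
\]
where $A^{(j)}$ acts on $j$ factors, commutes with $S_j$, and lies in the range of $\cC^{\otimes j}$. The constant term is $A^{(0)}=\tr(A\rho^{\otimes n})=g(\rho)$. A random $n$-subset of $[m]$ contains a given $j$-set with probability $\binom nj/\binom mj$. Thus
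\[
\widehat A=\sum_{j=0}^n\frac{\binom nj}{\binom mj}\sum_{S\subseteq[m],\,|S|=j}A^{(j)}_S .
\]
Terms with different sets $S$ are orthogonal. So the mean is $g(\rho)$, and the variance is
\begin{equation}\label{eq:var}
\|\widehat A-g(\rho)I\|_\rho^2=\sum_{j=1}^n\binom mj^{-1}\Big\|\binom njA^{(j)}\Big\|_\rho^2 .
\end{equation}

We now relate $A^{(j)}$ to $g$. Let $B_j$ be the operator on $j$ factors that commutes with $S_j$ and satisfies $\tr(B_jZ^{\otimes j})=\sum_{|k|=j}g_kZ^k$. Pairing any factor of $A^{(j)}$ with $\rho$ gives zero. Hence, for traceless $Z$,
\[
g(\rho+Z)=\tr\big(A(\rho+Z)^{\otimes n}\big)=\sum_j\binom nj\tr\big(A^{(j)}Z^{\otimes j}\big).
\]
Comparing degrees shows that $\tr(B_jZ^{\otimes j})=\binom nj\tr(A^{(j)}Z^{\otimes j})$ for traceless $Z$.

For an arbitrary matrix $X$, put $Z=X-\tr(X)\rho$. This matrix is traceless, and $\tr(\cC(B)X)=\tr(BZ)$ for every $B$. Consequently
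\[
\tr\big(\cC^{\otimes j}(B_j)X^{\otimes j}\big)=\tr(B_jZ^{\otimes j})=\binom nj\tr\big(A^{(j)}Z^{\otimes j}\big)=\binom nj\tr\big(A^{(j)}X^{\otimes j}\big).
\]
An operator that commutes with $S_j$ is determined by its pairings with all $X^{\otimes j}$. Therefore $\binom njA^{(j)}=\cC^{\otimes j}(B_j)$, and its norm is at most $\|B_j\|_\rho$.

It remains to compute this norm. A pair of words $\mathbf a,\mathbf b\in[d]^j$ defines a matrix $k$, where $k_{ab}$ counts the positions at which $\mathbf a$ has $a$ and $\mathbf b$ has $b$. Each $k$ with $|k|=j$ arises from $j!/k!$ pairs, and for each of them $(B_j)_{\mathbf b,\mathbf a}=g_k\,k!/j!$. So
\[
\|B_j\|_\rho^2=\sum_{\mathbf a,\mathbf b}\alpha_{a_1}\cdots\alpha_{a_j}\,|(B_j)_{\mathbf b,\mathbf a}|^2=\frac1{j!}\sum_{|k|=j}k!\,|g_k|^2\alpha^{[k]} .
\]
Substituting in~\eqref{eq:var} proves the lemma, since $j!\binom mj=(m)_j$.
\end{proof}

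Two claims prepare the proof of Lemma~\ref{lem:coef}. The first compares a complex fingerprint law with a true one.

\begin{cl}\label{cl:chi}
Let $y\in\R^\Omega$ be nonnegative and nonzero, and let $R=P_n(y/\|y\|_1)$. If $z\in\C^\Omega$ vanishes wherever $y$ does, then
\[
\Big\|e^{n(1-\sum_sz_s)}P_n(z)\Big\|_R^2\le\exp\Big(n\sum_s\frac{|z_s-y_s|^2}{y_s}\Big).
\]
\end{cl}

\begin{proof}
Discard the coordinates where $y$ vanishes. Apply the Cauchy--Schwarz inequality to the words with each given fingerprint, and then use $t\le e^{t-1}$. This gives
\[
\|P_n(z)\|_R^2\le\sum_{\omega\in\Omega^n}\prod_{i=1}^n\frac{|z_{\omega_i}|^2}{y_{\omega_i}/\|y\|_1}
=\Big(\|y\|_1\sum_s\frac{|z_s|^2}{y_s}\Big)^n
\le\exp\Big(n\Big(\|y\|_1+\sum_s\frac{|z_s|^2}{y_s}-2\Big)\Big).
\]
Multiply by $\exp(2n(1-\operatorname{Re}\sum_sz_s))$, and note that $y_s+|z_s|^2/y_s-2\operatorname{Re}z_s=|z_s-y_s|^2/y_s$.
\end{proof}

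The second claim controls the square roots of perturbed eigenvalues.

\begin{cl}\label{cl:root}
Let $S=\diag(s_1,\dots,s_r)$ be real, and let $E$ be a complex $r\times r$ matrix. The eigenvalues of $S(S+E)$ can be listed as $w_1^2,\dots,w_r^2$ with $\sum_i|w_i-s_i|^2\le\|E\|_F^2$.
\end{cl}

\begin{proof}
Let $v_1^2,\dots,v_r^2$ be these eigenvalues, and consider
\[
H=\begin{pmatrix}0&S\\S&0\end{pmatrix},\qquad H'=\begin{pmatrix}0&S\\S+E&0\end{pmatrix}.
\]
The eigenvalues of $H$ are $\pm s_i$. The characteristic polynomial of $H'$ is $\det(t^2I-S(S+E))$, so its eigenvalues are $\pm v_l$. By Lemma~\ref{lem:kahan}, these two lists of length $2r$ can be matched with total squared distance at most $2\|E\|_F^2$.

Forgetting signs turns this matching into a $2$-regular bipartite multigraph between the indices $i$ and the indices $l$. Such a graph is a union of two perfect matchings, and one of them has cost at most $\|E\|_F^2$. If that one pairs $i$ with $l$, take $w_i$ to be whichever of $\pm v_l$ is closer to $s_i$.
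\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coef}]
Conjugation by a diagonal unitary $\diag(e^{\mathrm i\theta_a})$ fixes $\rho$ and preserves $G$. It multiplies $Z^k$ by $\exp(\mathrm i\sum_{a,b}k_{ab}(\theta_a-\theta_b))$. Hence $c_k=0$ unless $k$ is balanced.

\medskip\noindent\emph{The reference distribution.}
For a possibly empty list $h=(h_1,\dots,h_\ell)$ of positive integers, add $\ell$ dummy elements to the domain and put
\[
y^h=(\alpha_1,\dots,\alpha_d,\,h_1/n,\dots,h_\ell/n),\qquad R^h=P_n\big(y^h/\|y^h\|_1\big).
\]
There are exactly $2^{25j}$ such lists with sum at most $25j$. Let $R_j$ be the average of $R^h$ over them. For each of these lists and every vector $v$,
\begin{equation}\label{eq:mix}
\|v\|_{R_j}^2\le2^{25j}\,\|v\|_{R^h}^2 .
\end{equation}

\medskip\noindent\emph{The perturbation.}
Fix a balanced $k$ with $|k|=j$. Let $I$ be the set of indices of its nonzero rows. Then $|I|\le j$, and $k$ is supported on $I\times I$. Let $W$ be any complex matrix with $|W_{ab}|=\sqrt{k_{ab}}$ for all $a,b$, and set
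\[
Z_{ab}=\frac{\sqrt{u_a}}{n}\,W_{ab}.
\]
We will show that
\begin{equation}\label{eq:growth}
\|G(\rho+Z)\|_{R_j}^2\le C^j .
\end{equation}

Write $x_a=n\alpha_a$. Call $a$ \emph{heavy} if $x_a\ge1$, and \emph{light} otherwise. Thus $u_a=x_a$ for heavy $a$, and $u_a=1$ for light $a$. Outside $I$, the matrix $\rho+Z$ is diagonal with entries $\alpha_a$. On the block $I\times I$, we have $n(\rho+Z)=S(S+E)$, where
\[
S=\diag\big(\sqrt{u_a}\big)_{a\in I},\qquad E=W+\diag\Big(\frac{x_a-u_a}{\sqrt{u_a}}\Big)_{a\in I}.
\]
The last diagonal matrix has entries in $[-1,0]$, and $\|W\|_F^2=j$. Hence $\|E\|_F\le2\sqrt j$. By Claim~\ref{cl:root}, the eigenvalues of this block of $\rho+Z$ can be written as $w_a^2/n$ for $a\in I$, where the numbers $t_a=|w_a-\sqrt{u_a}|$ satisfy $\sum_at_a^2\le4j$. Put $L_a=\max\{1,t_a^2\}$, so that
\begin{equation}\label{eq:L}
\sum_{a\in I}L_a\le|I|+4j\le5j .
\end{equation}

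\medskip\noindent\emph{Relabeling the eigenvalues.}
We now choose a list $h$, and place the eigenvalues of $\rho+Z$ in a vector $z$ indexed like $y=y^h$. The \emph{cost} of a coordinate $s$ is $n|z_s-y_s|^2/y_s$. There are three cases.
\begin{itemize}
\item Suppose that $a\notin I$. Put $z_a=\alpha_a$, at no cost.

\item Suppose that $a\in I$ is heavy and $t_a\le\sqrt{u_a}$. Put $z_a=w_a^2/n$. Since $|w_a^2-u_a|\le t_a(2\sqrt{u_a}+t_a)\le3t_a\sqrt{u_a}$, the cost is at most $9t_a^2\le9L_a$.

\item For every other $a\in I$ we have $u_a\le L_a$, and hence $|w_a|^2\le(\sqrt{u_a}+t_a)^2\le4L_a$. Put $z_a=0$, which costs $x_a\le L_a$. Append the integer $h_a=\lfloor|w_a|^2\rfloor+1\le5L_a$ to the list, and place $w_a^2/n$ on the new dummy element. This costs $|w_a^2-h_a|^2/h_a\le4h_a\le20L_a$.
\end{itemize}
By~\eqref{eq:L}, the list has sum at most $25j$, and the total cost is at most $21\cdot5j=105j$.

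The vector $z$ vanishes wherever $y$ does. It consists of the eigenvalues of $\rho+Z$ together with some zeros, so $G(\rho+Z)=e^{n(1-\sum_sz_s)}P_n(z)$. Claim~\ref{cl:chi} and~\eqref{eq:mix} now give
\[
\|G(\rho+Z)\|_{R_j}^2\le2^{25j}e^{105j}\le C^j,
\]
which is~\eqref{eq:growth}. Although the list $h$ depends on $W$, the distribution $R_j$ depends on neither $W$ nor $k$.

\medskip\noindent\emph{Extracting the coefficient.}
Choose the phases of the nonzero entries of $W$ independently and uniformly. Cauchy's formula says that $c_k=\E[G(\rho+Z)/Z^k]$. The modulus of $Z^k$ is the same for all phases, and satisfies
\[
|Z^k|^2=n^{-2j}\,u^{[k]}\prod_{k_{ab}>0}k_{ab}^{\,k_{ab}}\ge n^{-2j}\,u^{[k]}\,k! .
\]
The triangle inequality for $\|\cdot\|_{R_j}$, together with~\eqref{eq:growth}, gives $\|c_k\|_{R_j}^2\le C^j/|Z^k|^2$. This proves the lemma.
\end{proof}

\section{Sample vs.\ copy complexities of label-invariant tasks (Proof of Theorem~\ref{thm:test-inf})}\label{sec:test}

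A \emph{label-invariant task} consists of a set of allowed inputs in $\Delta_d$ and a set of correct answers for each allowed input, both unchanged by relabeling. In its \emph{quantum version}, the algorithm receives copies of an arbitrary state whose spectrum is an allowed input.

\begin{theo}\label{thm:task}
Suppose that a label-invariant task can be solved with $n$ samples and success probability $p$, and that $K_n(\alpha)\le\kappa$ for all allowed inputs $\alpha$. Then for every $0<\delta\le1$, its quantum version can be solved with $\lceil C_0n\kappa/\delta^2\rceil$ copies and success probability at least $p-\delta$.
\end{theo}

\begin{proof}
Compute $\beta$ as in Theorem~\ref{thm:learn}, and relabel it by a uniformly random permutation of $[d]$. Draw $n$ samples from the result and give them to the classical algorithm.

The law of $n$ samples from a random relabeling of any fixed distribution is invariant under permuting positions and under permuting symbols. Conditioned on the fingerprint, it is therefore uniform over the words in $[d]^n$ with that fingerprint. It follows that, given $\beta$, our word is at distance $\TV(P_n(\beta),P_n(\alpha))$ from $n$ samples of a random relabeling of $\alpha$. On the latter, the classical algorithm gives a correct answer for $\alpha$ with probability at least $p$. The expected distance is at most $\delta$.
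\end{proof}

\begin{theo}[Theorem~\ref{thm:test-inf} formalized]\label{thm:test}
Let $\cP\subseteq\Delta_d$ be a label-invariant property, and let $0\le\eta<\eps\le2$. Let $\Lambda$ be the sample complexity of $(\eta,\eps)$-testing $\cP$, and let $Q$ be the copy complexity of $(\eta,\eps)$-testing the corresponding spectrum property. Then, for an absolute constant $C_1$,
\[
\Lambda\le Q\le C_1\,\Lambda\cdot\min\{\Lambda,d\}.
\]
\end{theo}

\begin{proof}
The state $\diag(\alpha)^{\otimes Q}$ is the mixture of basis states given by $Q$ samples from $\alpha$. So a classical algorithm with $Q$ samples can simulate any measurement of it, and $\Lambda\le Q$.

For the upper bound we may assume that $\Lambda\ge1$. Taking the majority of five runs gives a tester with $n=5\Lambda$ samples and success probability at least $3/4$. Testing is a label-invariant task, and a state and its spectrum have the same distance from the property. Apply Theorem~\ref{thm:task} with $\kappa=\min\{n,d\}$ and $\delta=1/12$.
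\end{proof}

\begin{coro}\label{cor:app}
Fix a constant accuracy or proximity parameter. The following numbers of copies suffice for states of dimension $d$.
\begin{enumerate}
\item[(i)] $\Oh(d^2/\log^2d)$, for estimating the von Neumann entropy additively, or the sorted spectrum in $\ell_1$ distance.
\item[(ii)] $\Oh(r^2/\log^2r)$, for testing whether the rank is at most $r$, for any $r\ge2$ and any $d$.
\item[(iii)] $\Oh(d^{1+1/s}/\log d)$, for estimating the R\'enyi entropy of a fixed order $0<s<1$ additively.
\end{enumerate}
\end{coro}

\begin{proof}
The corresponding classical tasks can be solved with $\Oh(d/\log d)$ samples~\cite{VV17}, $\Oh(r/\log r)$ samples~\cite{VV17,FH25}, and $\Oh(d^{1/s}/\log d)$ samples~\cite{AOST17}, respectively, with any constant success probability below $1$. Apply Theorem~\ref{thm:task} with $\kappa=\min\{n,d\}$.
\end{proof}

\section{A matching lower bound (Proof of Theorem~\ref{thm:lb-inf})}\label{sec:lb}

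\begin{theo}[Theorem~\ref{thm:lb-inf} formalized]\label{thm:lb}
There is an absolute constant $B$ such that for all integers $1\le\kappa\le n$ there are distributions $\alpha^{(1)},\alpha^{(2)}$ with the following properties.
\begin{enumerate}
\item[(i)] $Bn$ samples distinguish the relabelings of $\alpha^{(1)}$ from those of $\alpha^{(2)}$ with probability at least $2/3$, and $K_{Bn}(\alpha^{(b)})\le1+B\kappa$ for $b=1,2$.
\item[(ii)] At least $n\kappa$ copies are needed to distinguish states with spectrum $\alpha^{(1)}$ from states with spectrum $\alpha^{(2)}$ with probability at least $2/3$.
\end{enumerate}
\end{theo}

We use the quantum birthday bound of~\cite{CHW07} in the following form, and include its short proof.

\begin{lem}\label{lem:birthday}
Let $\sigma$ be maximally mixed on a subspace of dimension $D$, and let $\ell\le D$. The outcome of weak Schur sampling on $\sigma^{\otimes\ell}$ is within total variation distance $\ell/(2D)$ of the Plancherel distribution $\mathrm{Pl}(\lambda)=\chi^\lambda(1^\ell)^2/\ell!$.
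\end{lem}

\begin{proof}
If $\pi\in S_\ell$ has $c(\pi)$ cycles, then $\tr(\pi\sigma^{\otimes\ell})=D^{c(\pi)-\ell}$. By Fact~\ref{fact:sw}(iii) and the orthogonality of characters,
\[
\sum_\lambda\frac{\Pr[\lambda]^2}{\mathrm{Pl}(\lambda)}=\sum_{\pi\in S_\ell}D^{2(c(\pi)-\ell)}=\prod_{i=0}^{\ell-1}\Big(1+\frac i{D^2}\Big)\le e^{\ell^2/(2D^2)}\le1+\frac{\ell^2}{D^2}.
\]
So the $\chi^2$ divergence is at most $\ell^2/D^2$. The total variation distance is at most half of its square root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Put $D=\kappa^2$, $q=\kappa/(4n)$ and $d=2D+1$. For $b=1,2$, let $\alpha^{(b)}$ have one entry $1-q$ and $bD$ entries $q/(bD)$, with any remaining entries equal to zero.

\textbf{(i)} The largest entry is at least $3/4$, so a constant number of samples identifies its label with probability at least $0.99$. Samples with other labels are uniform on a set of size $bD$. Counting collisions among $\Oh(\sqrt D)$ of them determines $b$ with probability at least $0.9$~\cite{GR00,BFRSW00}. With probability at least $0.99$, we obtain that many of them from $\Oh(\sqrt D/q)=\Oh(n)$ samples. Finally, $K_{Bn}(\alpha^{(b)})\le1+Bnq\le1+B\kappa$.

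\textbf{(ii)} Let $\sigma_b$ be maximally mixed on a $bD$-dimensional subspace of $\C^{2D}$. For a Haar random unitary $V$ on $\C^{2D}$, the state
\[
\rho_b=(1-q)\,|0\rangle\langle0|\;\oplus\;q\,V\sigma_bV^\dagger
\]
has spectrum $\alpha^{(b)}$. We can prepare $\rho_b^{\otimes m}$ by marking each of the $m$ positions independently with probability $q$. Each marked position receives a copy of $V\sigma_bV^\dagger$, and every other position receives $|0\rangle\langle0|$.

Condition on the set of marked positions, let $\ell$ be its size, and average over $V$. By Fact~\ref{fact:sw}(iv), the trace distance between the cases $b=1$ and $b=2$ equals the total variation distance between the outcomes of weak Schur sampling on $\sigma_1^{\otimes\ell}$ and $\sigma_2^{\otimes\ell}$. This is at most $\ell/D$, by Lemma~\ref{lem:birthday} if $\ell\le D$ and trivially otherwise.

By convexity, the acceptance probabilities of any algorithm in the two cases differ by at most $\E[\ell]/D=qm/D$. They must differ by at least $1/3$, and so $m\ge D/(3q)=4n\kappa/3$.
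\end{proof}

\end{document}
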